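\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Gau}{\mathbb G}
\newcommand{\g}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cas}{\operatorname{Cas}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Lattice Yang-Mills on Slabs]{String Tension and Dimensional Reduction for Lattice Yang-Mills on Slabs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the weak-coupling asymptotics of the string tension of Wilson's lattice gauge theory on slabs $\Z^2\times B\subset\Z^d$, prove Casimir scaling for the $k$-strings of $SU(N)$, and identify the continuum limit as planar quantum Yang-Mills theory. The cross-section $B$ is allowed to grow as a small power of the inverse coupling.
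\end{abstract}
\maketitle

\section{Introduction}

In this paper we compute the confining force of Wilson's lattice gauge theory at weak coupling on a slab $\Z^2\times B$. Here $d\geq3$, the gauge group is compact and connected, and $B$ is a box in $\Z^{d-2}$ with $M$ sites and free boundary. For $SU(N)$ and the fundamental representation the result is an area law, valid for rectangles of all sizes, with string tension
\begin{equation}\label{e:intro}
\sigma=\frac{N^2-1}{2N\beta M}\bigl(1+O(\beta^{-\eta})\bigr)\qquad(\beta\to\infty),
\end{equation}
uniformly for $M\leq\beta^\kappa$, where $\eta,\kappa>0$. We prove the corresponding formula for the lowest representation with any given central character. We also show that, with lattice spacing $(\beta M)^{-1/2}$, the holonomies converge to those of quantum Yang-Mills theory on the plane. The full statements are in section \ref{s:main}.

Confinement at weak coupling is largely open above two dimensions; see Chatterjee \cite{Ch19,Ch21}. Our results settle the slab versions, for the periodic infinite-volume state, of the area law and continuum limit problems in \cite{Ch19}. The form of the answer is what dimensional reduction predicts (compare \cite{AP}): the transverse modes are heavy, and should leave behind a planar gauge field. In particular the tensions of $k$-strings should follow Casimir scaling and not the competing sine law, two predictions that are discussed in \cite{Gre,BT}. We prove nothing about the full lattice $\Z^d$. Nor do we treat periodic cross-sections, which carry additional light fields.

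The area law is known at strong coupling, by Osterwalder and Seiler \cite{OS} and, in a larger range, by Cao, Nissim and Sheffield \cite{CNS}. For $U(1)$ in three dimensions see G\"opfert and Mack \cite{GM} and the recent preprint \cite{To}. Borgs \cite{Bo} treated spatial loops at high temperature, and Shen \cite{Sh} proved a mass gap for anisotropic actions in which some of the couplings may be large. On a slab, comparison with the center \cite{Fr,MP} gives an area law for $SU(N)$ at every coupling, but with a tension exponentially small in $\beta M$. We know of no earlier proof of \eqref{e:intro} for a non-abelian group and $M>1$. The planar theory was constructed by Gross, King and Sengupta \cite{GKS} and Driver \cite{Dr}. The convergence theorems of \cite{Dr,CS,DN,LN} concern plaquette actions on surfaces, where the lattice theory is exactly solvable.

Our proof uses lasso holonomies as coordinates on the slab, and deforms the action to one for which they are independent. A square of side $\sqrt{\beta M}$ has $\beta M$ sites, so the effect of the deformation has to be known with an error $o(1/(\beta M))$ per site. We obtain this precision in section \ref{s:dec}, which is the main part of the work. To pass from one torus to infinite volume we adapt the doubling argument of OpenAI's proof of the Haldane gap \cite{OAI} (see also Grover \cite{Gro}), and the electric flux inequalities of Borgs and Seiler \cite{BS} and Tomboulis and Yaffe \cite{TY}.

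\section{Slabs, Twists, and Transfer Operators}\label{s:set}

Let $G\subset U(N)$ be a closed connected subgroup of dimension $D\geq1$, with Lie algebra $\g$. We use the inner product $X\cdot Y=\Re\Tr(X^*Y)$ on matrices, fix an orthonormal basis $E_1,\ldots,E_D$ of $\g$, and put
$$s(g)=\Re\Tr(I-g)=\tfrac12|g-I|^2.$$
An irreducible unitary representation $\rho$ has a dimension $d_\rho$, a central character $\chi_\rho$, and a Casimir number given by $-\sum_a\rho_*(E_a)^2=\Cas(\rho)I$. Normalized traces are written $\tr$. Positive constants $C,c$, including those in exponents, depend only on $G$ and $d$ unless we say otherwise.

Let $B\subset\Z^{d-2}$ be a product of integer intervals containing $0$, and let $M=|B|$. A plaquette is \emph{horizontal} if it spans the first two directions. The \emph{base layer} is $\Z^2\times\{0\}$; by translating $B$, any layer can be made the base layer. A \emph{column} consists of all the edges and plaquettes lying over a closed unit square of the plane.

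A configuration assigns $U_e\in G$ to each oriented edge, with $U_{e^{-1}}=U_e^{-1}$. The holonomy of a path $\gamma=e_1\cdots e_k$ is $U_\gamma=U_{e_1}\cdots U_{e_k}$. The boundary of a plaquette $q$ in directions $i<j$ starts at its least corner in direction $i$, and has holonomy $U_q$. On $\Z_m\times\Z_n\times B$ set
$$S=\sum_qs(U_q),\qquad Z(m,n)=\int e^{-\beta S}\,dU,$$
where $dU$ is unit mass Haar measure. We write $\E_{m,n}$ for expectation under $Z^{-1}e^{-\beta S}dU$.

For $z$ in the center of $G$, the \emph{twisted action} $S_z$ of 't~Hooft \cite{tH} is obtained by replacing $U_q$ by $z^{-1}U_q$ on the $M$ horizontal plaquettes over one unit square. Let $Z_z$ be its partition function. Multiplying the $M$ edge variables over a side of that square by $z^{\pm1}$ moves the twist to the adjacent square. Thus its position is immaterial, and twists $z$ and $z^{-1}$ cancel. A reflection turns $z$ into $z^{-1}$, so $Z_z(m,n)=Z_{z^{-1}}(m,n)=Z_z(n,m)$. For a character $\chi$ of the center let
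$$\widehat Z_\chi(m,n)=\int\overline{\chi(z)}\,Z_z(m,n)\,dz.$$

The transfer operator $K$ acts on functions of the configuration on the slice $\Z_m\times B$. With $S'$ the action of the slice, its kernel is
$$K(U,U')=e^{-\beta S'(U)/2}\prod_ee^{-\beta s(U_eU_e'^{-1})}\;e^{-\beta S'(U')/2}.$$
This kernel is continuous and positive semidefinite, since $e^{\beta\, g\cdot h}$ is a positive semidefinite kernel. It is also strictly positive. Hence $K\geq0$ is trace class, and its top eigenvalue $\lambda(m)$ is simple, with a positive unit eigenfunction $\Omega$ invariant under all symmetries of $K$. Let $\Pi$ project onto the gauge-invariant functions. Let $\Pi_\chi$ project onto those which, in addition, are multiplied by $\chi(z)$ when the edge variables over one edge of $\Z_m$ are multiplied by $z$. Then
\begin{equation}\label{e:traces}
Z(m,n)=\Tr(\Pi K^n),\qquad \widehat Z_\chi(m,n)=\Tr(\Pi_\chi K^n).
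\end{equation}
By \eqref{e:traces} and symmetry, $Z^{1/mn}$ and $\widehat Z_\chi^{1/mn}$ are nonincreasing in both $m$ and $n$. In particular,
\begin{equation}\label{e:sector}
\|\Pi_\chi K\|^{1/m}\leq\widehat Z_\chi(L,L)^{1/L^2}\qquad(m\geq L).
\end{equation}
We denote the cylinder state $\lim_n\E_{m,n}$ by $\E_{m,\infty}$.

Finally we recall reflection positivity. For $m$ even, a \emph{mirror} is a pair of hyperplanes $x_1=i$, $x_1=i+m/2$ with $i$ an integer, and similarly in the second direction. Given the $\sigma$-algebra $\mathcal M$ of the edges in a mirror, the two halves are independent, and their laws are mirror images. So if $F$ depends on one closed half and $F^\vee$ is its mirror image, then
\begin{equation}\label{e:rp}
\E\bigl[F\,\overline{F^\vee}\bigr]=\E\bigl|\E[F\mid\mathcal M]\bigr|^2\geq0.
\end{equation}
When $m,n$ are both even this implies the chessboard estimate \cite{FILS}: if $F\geq0$ depends on one column, and $F_x$ are its $mn$ images under repeated reflection, then
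\begin{equation}\label{e:chess}
\E F\leq\Bigl(\E\prod_xF_x\Bigr)^{1/mn}.
\end{equation}
Both facts, and the remarks on moving twists, also hold if the plaquettes carry weights that depend only on their directions and their position in $B$.

\section{Review of the Planar Theory}\label{s:planar}

In this section $B$ is a point and the coupling is a large number $b$. Let
$$d\mu_b(g)=I(b)^{-1}e^{-bs(g)}dg,\qquad \int\pi(g)\,d\mu_b(g)=\hat\mu_b(\pi)I,$$
where $I(b)\asymp b^{-D/2}$ is the normalizing constant, $\pi$ runs over the irreducible representations, and $0\leq\hat\mu_b(\pi)\leq1$. Put $\zeta(b,V)=\sum_\pi\hat\mu_b(\pi)^V\geq1$. The usual character expansion (see \cite{LN}, for instance) gives the twisted partition function of a torus with $V$ plaquettes as
\begin{equation}\label{e:migdal}
I(b)^V\sum_\pi\chi_\pi(z)\,\hat\mu_b(\pi)^V.
\end{equation}
It also shows that the law of the untwisted configuration on a square of $V'$ plaquettes, with boundary loop $\gamma$, has density
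\begin{equation}\label{e:density}
\zeta(b,V)^{-1}\sum_\pi\hat\mu_b(\pi)^{V-V'}\tr\pi(U_\gamma)
\end{equation}
with respect to the theory on that square with free boundary.

\begin{lemma}\label{l:heat}
For all integers $V\geq b$,
$$\sum_\pi\bigl|\hat\mu_b(\pi)^V-e^{-\Cas(\pi)V/2b}\bigr|\leq C/b.$$
\end{lemma}

\begin{proof}
The number of $\pi$ with $\Cas(\pi)\leq y$ grows polynomially in $y$, and only the trivial representation has $\Cas(\pi)=0$. Write $g=e^X$ with $|X|$ minimal. By Laplace's method, under $\mu_b$ the second moments of the components of $X$ are $\delta_{aa'}/b+O(b^{-2})$, and $|X|^4$ has mean $O(b^{-2})$. Since $\|\pi_*(X)\|^2\leq\Cas(\pi)|X|^2$,
\begin{equation}\label{e:coef}
\hat\mu_b(\pi)=1-\Cas(\pi)/2b+O\bigl(\Cas(\pi)^2/b^2\bigr).
\end{equation}
The Laplacian of the density of $\mu_b$ has $L^1$ norm at most $C_1b$, whence $\hat\mu_b(\pi)\leq C_1b/\Cas(\pi)$. The terms with $\Cas(\pi)>2C_1b$ therefore have an exponentially small sum.

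For the other terms, use $1-\cos y\geq y^2/3$ ($|y|\leq1$) on the ball $|X|^2\leq1/(2C_1b)$, where the density of $\mu_b$ is at least $cb^{D/2}$. This gives $\hat\mu_b(\pi)\leq1-c\Cas(\pi)/b$. With $t=V/b\geq1$, it follows from \eqref{e:coef} that these terms sum to at most $Cb^{-1}\sum_\pi t\Cas(\pi)^2e^{-ct\Cas(\pi)}\leq C/b$.
\end{proof}

Let $\gamma\mapsto H_\gamma$ be the Yang-Mills holonomy field on the plane \cite{GKS,Dr,Le}. We need it only on \emph{rectilinear} loops, that is, polygonal loops based at $0$ with sides parallel to the axes. Finitely many such loops lie in a rectangular grid. They are words in the lassos which run along the first axis, then parallel to the second, around one cell of the grid, and back. The holonomies of these lassos are independent, each distributed as Brownian motion on $G$, with generator $\frac12\Delta$, at a time equal to the area of the cell. (See \cite[Sections 4 and 5]{AS} for the same description on polar grids.) For the lattice theory with free boundary the same holds, with the law $\mu_b^{*k}$ for a cell of $k$ plaquettes.

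Let $\gamma^{(b)}$ be the lattice loop obtained by applying $x\mapsto\lfloor\sqrt b\,x\rfloor$ to the coordinates of the corners of $\gamma$.

\begin{lemma}\label{l:planar}
Let $\gamma_1,\ldots,\gamma_k$ be rectilinear loops, and let $f$ be continuous on $G^k$ with $|f|\leq1$. If $t$ is large and $L^2/b\to t$ as $b\to\infty$, then
$$\limsup_{b\to\infty}\bigl|\E_{2L,2L}f\bigl(U_{\gamma_1^{(b)}},\ldots,U_{\gamma_k^{(b)}}\bigr)-\E f(H_{\gamma_1},\ldots,H_{\gamma_k})\bigr|\leq Ce^{-ct}.$$
\end{lemma}

\begin{proof}
The lattice loops lie in a square of side $L$. By Lemma \ref{l:heat} the density \eqref{e:density} of this square is $1+O(e^{-ct})+O(1/b)$. With free boundary, the independent lasso holonomies converge in law to those of $H$, by \eqref{e:coef}.
\end{proof}

\section{Lasso Coordinates}\label{s:lasso}

We now return to the slab, and single out a family of plaquettes whose holonomies can serve as coordinates. Write $X_r=[-r,r]^2\times B$.

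\begin{definition}
An edge or plaquette whose largest direction is $j$ is \emph{axial} if it lies in $\{x_{j+1}=\cdots=x_d=0\}$.
\end{definition}

The axial edges form a spanning tree of the slab, and of each $X_r$. The horizontal axial plaquettes are those of the base layer. We reserve the letter $p$ for axial plaquettes.

Let $e$ be a non-axial edge in direction $i$, and let $j>i$ be the last index with $x_j\neq0$ on $e$. Moving $e$ one step towards $x_j=0$ sweeps out an axial plaquette, whose two sides in direction $j$ are axial. We call $e$ its \emph{outer edge}. This is a bijection between non-axial edges and axial plaquettes.

Let $g_x$ be the holonomy of the tree path from $0$ to $x$. For an edge from $x$ to $y$, and for an axial plaquette with least corner $x$, put
$$\widetilde U_e=g_xU_eg_y^{-1},\qquad h_p=g_xU_pg_x^{-1}.$$
Thus $h_p$ is the holonomy of a lasso around $p$. We have $\widetilde U_e=I$ on the tree, and solving for outer edges recursively shows that $\widetilde U_e$, for $e\subset X_r$, is a word of length at most $2r+M$ in the $h_p^{\pm1}$, $p\subset X_r$. In the same way, the coboundary $\dd\alpha$ of a real $1$-cochain $\alpha$ can be prescribed arbitrarily on the axial plaquettes.

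A non-axial plaquette $q$ can also be moved one step towards $x_j=0$, where $j$ is the last index with $x_j\ne0$ on $q$. It sweeps out a cube whose four side faces are axial, and it becomes axial after fewer than $M$ such steps. So $U_q$ is a product of at most $4M$ conjugates of holonomies $U_p^{\pm1}$, with each $p$ lying over the projection of $q$ to the plane. Correspondingly,
\begin{equation}\label{e:jq}
(\dd\alpha)_q=\sum_pj_q(p)(\dd\alpha)_p,\qquad\|j_q\|_1\leq4M.
\end{equation}
The vector $j_q$ is determined by this identity. It is therefore also the vector of exponent sums of the word in the $h_p$ that represents the lasso around $q$.

Let $\phi$ be the indicator function of the plaquettes of the base layer. We call a finitely supported real function $u$ on the axial plaquettes \emph{neutral} if $(\phi,u)=\sum_p\phi(p)u(p)=0$. By construction,
\begin{equation}\label{e:fluxj}
(\phi,j_q)=1\ \text{ if $q$ is horizontal},\qquad(\phi,j_q)=0\ \text{ otherwise}.
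\end{equation}

Here is the deformation of the action. Let $\nu_q(0)$ be $M$ on the base layer, $1$ on the other axial plaquettes, and $0$ elsewhere. For $0\leq\tau\leq1$ put
$$\nu_q(\tau)=(1-\tau)\nu_q(0)+\tau,\qquad S^\tau=\sum_q\nu_q(\tau)s(U_q).$$
A superscript $\tau$ will refer to this action. Thus $S^1$ is Wilson's action, and \emph{the weights of the horizontal plaquettes over a unit square add up to $M$ for every $\tau$}. With $S^*=\sum_ps(U_p)$, the product representation of $U_q$ gives
\begin{equation}\label{e:sandwich}
S^*\leq S^\tau\leq CM^CS^*.
\end{equation}

\begin{lemma}\label{l:factor}
Let $k\leq CM$ be the number of axial plaquettes per site of the plane, and let $V=mn$. At $\tau=0$ the configuration on the base layer of $\Z_m\times\Z_n\times B$ has the law of the planar theory with coupling $\beta M$, and
$$Z_z^0(m,n)=I(\beta)^{(k-1)V}I(\beta M)^V\sum_\pi\chi_\pi(z)\,\hat\mu_{\beta M}(\pi)^V.$$
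Moreover, $\int e^{-bS^*}dU=I(b)^{kV}\zeta(b,V)$.
\end{lemma}

\begin{proof}
Integrate over the outer edges of the axial plaquettes not in the base layer, taking the edges of direction $i$ in decreasing order of $\sum_{j>\max(i,2)}|x_j|$. When its turn comes, each occurs in only one remaining factor, so invariance of Haar measure gives the constant $I(\beta)$, or $I(b)$. What remains is the base layer, to which \eqref{e:migdal} applies.
\end{proof}

The quadratic approximation to $S^\tau$ is the operator $Q$, on $\ell^2$ of the axial plaquettes of $\Z^2\times B$, given by
$$(u,Qv)=\sum_q\nu_q(\tau)(j_q,u)(j_q,v).$$

\begin{lemma}\label{l:Q}
\begin{itemize}
\item[(i)] We have $1\leq Q\leq\Lambda$ for a number $\Lambda=CM^C\geq M$, and $Q(p,p')=0$ unless $p,p'$ lie in a common column.
\item[(ii)] A neutral $v$ supported in $X_r$ agrees on the axial plaquettes with $\dd\alpha$, for some $\alpha$ supported in $X_r$ with $\|\alpha\|_\infty\leq2\|v\|_1$.
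\item[(iii)] $Q\phi=M\phi$. In particular, $Q$ preserves neutrality.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{e:jq}, since $j_p=\one_p$, $\nu_p\geq1$, and $0\leq\nu_q\leq M$.

For (ii), the restriction of $v$ to the base layer is a combination of differences $\one_p-\one_{p'}$. Each of these is the coboundary of the signed indicator of the edges crossed by a simple dual path inside $[-r,r]^2$. This defines $\alpha$ on the base layer, with $|\alpha|\leq\|v\|_1$. Set $\alpha=0$ on the axial edges in directions $3,\ldots,d$, and solve for the remaining outer edges recursively.

For (iii), let $v$ be finitely supported but not necessarily neutral. Solve $\dd\alpha=v$ in any way on the base layer, and extend $\alpha$ as before. Outside a large square $\alpha$ is the same on every layer. By Stokes' formula the sum of $\dd\alpha$ over each layer is then $(\phi,v)$. By \eqref{e:fluxj}, $(\phi,Qv)$ is the sum of $\nu_q(\dd\alpha)_q$ over horizontal $q$, which is $M(\phi,v)$.
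\end{proof}

Let $\Gamma=Q^{-1}$, so that $0\leq\Gamma\leq1$. We shall use the finite-range approximation
\begin{equation}\label{e:neumann}
\Gamma'=\frac1\Lambda\sum_{0\leq k<r_0}\Bigl(1-\frac Q\Lambda\Bigr)^k,\qquad r_0=\lceil10\Lambda\log\beta\rceil.
\end{equation}
It has range at most $r_0$ in the planar directions and preserves neutrality. Both $\|Q\Gamma'-1\|$ and $\|\Gamma'-\Gamma\|$ are at most $\beta^{-10}$.

\section{Decoupling the Transverse Field}\label{s:dec}

In this section we show that the theories $\tau=0$ and $\tau=1$ are close on tori of side about $\sqrt{\beta M}$. We use the familiar principle that terms which vanish by the field equations can be removed from an action (compare L\"uscher and Weisz \cite{LW}), in the form of integration by parts.

Throughout, $\eps=\beta^{-1/2}$, $M\leq\beta^\kappa$, and $m,n\geq\sqrt\beta$ are even. We also use a length
$$\ell=\lfloor\beta^\theta\rfloor.$$
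The parameters are chosen in this order: first $\theta\in(0,1/5)$ small, then $\kappa$ small compared with $\theta$, then $\beta$ large. In particular $9r_0\leq\ell$. All estimates are uniform in $\tau,m,n,B,z$.

Write $\E$ for $\E^\tau_{m,n}$. Place the twist over the square $[m/2,m/2+1]\times[0,1]$, and set
$$\omega_z(F)=\frac1{Z^\tau}\int Fe^{-\beta S_z^\tau}dU.$$
This is a positive measure, and $\omega_I=\E$.

\begin{lemma}\label{l:mom}
For $k\geq1$ we have $\E|U_p-I|^k\leq C_k(M\eps)^k$. If $F$ depends only on $X_r$, where $r\leq\frac14\min(m,n)-1$, then $|\omega_z(F)|^2\leq\E|F|^2$.
\end{lemma}

\begin{proof}
Let $S_{\rm col}$ be the sum of the terms of $S^\tau$ in one column. A plaquette lies in at most four columns. Hence \eqref{e:chess}, \eqref{e:sandwich} and Lemmas \ref{l:factor} and \ref{l:heat} give
$$\E e^{\beta S_{\rm col}/8}\leq\bigl(\E e^{\beta S^\tau/2}\bigr)^{1/mn}\leq C\Bigl(\frac{I(\beta/2)}{I(CM^C\beta)}\Bigr)^{CM}\leq e^{CM^2}.$$
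Since $|U_p-I|^2\leq2S_{\rm col}$ for a column containing $p$, the moment bound follows.

For the second claim choose a mirror separating $X_r$ from the twist, and put $J=e^{-\beta(S_z^\tau-S^\tau)}$. The mirror image of the twist $z$ is the twist $z^{-1}$, so $\E[JJ^\vee]=1$. Now $\omega_z(F)=\E\bigl[\E[J\mid\mathcal M]\,F\bigr]$, and we apply the Cauchy-Schwarz inequality and \eqref{e:rp}.
\end{proof}

Let $\Theta$ be the orthogonal projection of matrices onto $\g$. On $G$ it satisfies $\Theta(g^{-1})=-\Theta(g)$ and $\Theta(e^X)=X+O(|X|^3)$. Our field variables are
$$\xi_p=\eps^{-1}\Theta(h_p),\qquad\xi(u)=\sum_pu(p)\xi_p,\qquad\xi^a_p=E_a\cdot\xi_p.$$
By Lemma \ref{l:mom}, $\E|\xi_p|^k\leq C_kM^k$.

For $r_0\leq r\leq\beta^{1/4}$, the symbol $O_r(\delta)$ denotes a function of the edges of $X_{3r}$ whose $L^k(\E)$ norm is at most $C_kr^C\delta$ for every $k$. By Lemma \ref{l:mom} the same bounds then hold under $\omega_z$. An \emph{$r$-polynomial} is a polynomial of degree at most four in the $\xi^a_p$, $p\subset X_{3r}$, whose coefficients are bounded by $Cr^C$ and \emph{do not depend on $m,n,z$}. It is a \emph{triple product} if it is a linear combination of terms $\xi_p\cdot[\xi_{p'},\xi_{p''}]$.

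Consider a word $w$ of length at most $Cr^2$ in the $h_p^{\pm1}$, $p\subset X_{3r}$, and let $u$ be its vector of exponent sums. The function $s(e^X)=\frac12|X|^2+O(|X|^4)$ is even in $X$, so the Baker-Campbell-Hausdorff formula gives
\begin{align}
\eps^{-1}\Theta(w)&=\xi(u)+\eps\sum c_{pp'}[\xi_p,\xi_{p'}]+\eps^2P_3+O_r(\eps^3),\label{e:bch1}\\
\beta s(w)&=\tfrac12|\xi(u)|^2+\eps A+\eps^2P_4+O_r(\eps^3).\label{e:bch2}
\end{align}
The displayed terms are $r$-polynomials, $P_i$ has degree $i$, and $A$ is a triple product. No smallness assumption is needed for the remainders. Indeed, write $h_p=\exp X_p$ with $|X_p|\leq C|h_p-I|$, and apply Taylor's formula along $y\mapsto(\exp yX_p)_p$. The $k$-th derivative of $w$ is at most $C(Cr^2\max_p|X_p|)^k$, and Lemma \ref{l:mom} applies.

Orient the tree edges away from the origin, and the other edges in any way. If $e$ starts at $x$, then $g_x$ does not depend on $U_e$. The flow
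\begin{equation}\label{e:flow}
U_e\mapsto g_x^{-1}e^{t\eps E_a}g_xU_e,
\end{equation}
with all other edges fixed, therefore preserves Haar measure. Let $\partial_e^a$ be its generator. Let $\|H\|_{(k)}$ be the largest supremum norm of $H$ and its derivatives of order at most $k$ along right-invariant unit vector fields of the edge variables. A tree path uses each edge at most once, so
\begin{equation}\label{e:slow}
|\partial_e^aH|\leq\eps\|H\|_{(1)},\qquad\|\partial_e^aH\|_{(1)}\leq C\eps\|H\|_{(2)}.
\end{equation}

\begin{lemma}\label{l:ibp}
Let $r_0\leq r\leq\beta^{1/4}$, and let $u$ be neutral and supported in $X_r$, with $\|u\|_1\leq r$. There are vector fields $\mathcal D^a=\sum_{e\subset X_{2r}}\alpha_e\partial_e^a$, with $|\alpha_e|\leq Cr^C$, such that
\begin{equation}\label{e:ibp}
\omega_z\bigl(F\,\mathcal D^a(\beta S^\tau)\bigr)=\omega_z(\mathcal D^aF)
\end{equation}
for all smooth $F$, and, for $p\subset X_{3r}$,
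\begin{align}
\mathcal D^a(\beta S^\tau)&=\xi^a(u)+\eps\,E_a\cdot\mathcal B+\eps^2P^a+O_r(\eps^3),\label{e:DS}\\
\mathcal D^a\xi_p&=(\Gamma u)(p)E_a+\eps[E_a,\mathcal L_p]+\eps^2P^a_p+O_r(\eps^3).\label{e:Dxi}
\end{align}
The displayed terms are $r$-polynomials. Here $\mathcal B$ is a linear combination of brackets $[\xi_{p'},\xi_{p''}]$, $\mathcal L_p$ is a linear combination of the $\xi_{p'}$, $P^a$ is cubic, and $P_p^a$ is quadratic.
\end{lemma}

\begin{proof}
The vector $v=\Gamma'u$ is neutral and supported in $X_{2r}$. Choose $\alpha$ for it by Lemma \ref{l:Q}(ii). Then \eqref{e:ibp} holds because the flows \eqref{e:flow} preserve Haar measure and do not touch the twisted plaquettes.

The holonomy of a loop based at $0$ is the product of the $\widetilde U_{e'}$ along it. With the $g_x$ frozen at $t=0$, the flow \eqref{e:flow} replaces $\widetilde U_e$ in this product by $e^{t\eps E_a}\widetilde U_e$. The holonomy of the lasso around a plaquette $q$ thus becomes a word in the original $h_p$ and one more letter $e^{t\eps E_a}$, whose exponent sum is $(\dd\one_e)_q$. This letter enters \eqref{e:bch1} and \eqref{e:bch2} through the variable $tE_a+O(t^3)$. We may differentiate at $t=0$, by applying the Taylor estimate to the $t$-derivative of the word.

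After summing against $\alpha_e$ we obtain expansions of the stated form. Their leading terms are $\sum_q\nu_q(\dd\alpha)_q\,\xi^a(j_q)=\xi^a(Qv)$ and $v(p)E_a$. By \eqref{e:neumann}, replacing $Qv$ by $u$ and $v$ by $\Gamma u$ affects only the remainders.
\end{proof}

Let $\Gau$ denote expectation for the centered Gaussian field with $\Gau(\xi_p^a\xi_{p'}^{a'})=\delta_{aa'}\Gamma(p,p')$. Lemma \ref{l:ibp} involves only neutral vectors, so it cannot distinguish this field from one with a random constant curvature added. Reflection positivity excludes that possibility, because curvature is odd under reflection.

\begin{prop}\label{p:gauss}
For every smooth $H$, and every monomial $P$ of degree at most four in the $\xi_p^a$, $p\subset X_\ell$,
$$|\omega_z(HP)-\omega_z(H)\Gau(P)|\leq CM^C\ell^{-1/4}\|H\|_{(1)}.$$
\end{prop}

\begin{proof}
Assume $\|H\|_{(1)}\leq1$. Let $u$ be neutral and supported in $X_{2\ell}$ with $\|u\|_1\leq2$, and let $P$ be a monomial of degree at most three in the variables of $X_{2\ell}$. Lemma \ref{l:ibp} with $r=2\ell$ and $F=HP$, together with \eqref{e:slow}, gives
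\begin{equation}\label{e:wick}
\omega_z\bigl(H\xi^a(u)P\bigr)=\sum_{p'}(\Gamma u)(p')\,\omega_z\Bigl(H\frac{\partial P}{\partial\xi_{p'}^a}\Bigr)+O(\ell^C\eps).
\end{equation}
For $\theta$ small the error is $O(1/\ell)$.

Let $p_i$ be the plaquette $[i,i+1]\times[0,1]$ of the base layer, and put
$$a_{ij}=\E(\xi_{p_i}\cdot\xi_{p_j})-D\,\Gamma(p_i,p_j),\qquad-\ell-1\leq i,j\leq\ell.$$
Taking $z=I$, $H=1$ and $u=\one_{p_i}-\one_{p_{i'}}$ in \eqref{e:wick} gives $a_{ij}-a_{i'j}=O(1/\ell)$. As the matrix $(a_{ij})$ is symmetric, any two of its entries differ by $O(1/\ell)$.

Reflection in $x_1=0$ carries $h_{p_\ell}$ to $h_{p_{-\ell-1}}^{-1}$. Thus $\xi_{p_\ell}^\vee=-\xi_{p_{-\ell-1}}$, and \eqref{e:rp} gives $\E(\xi_{p_\ell}\cdot\xi_{p_{-\ell-1}})\leq0$. Also $|\Gamma(p_\ell,p_{-\ell-1})|\leq\beta^{-10}$ by \eqref{e:neumann}. Hence $a_{ij}\leq C/\ell$ for all $i,j$. For $\bar u=\ell^{-1}\sum_{0\leq i<\ell}\one_{p_i}$ we conclude that
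$$\E|\xi(\bar u)|^2\leq D(\bar u,\Gamma\bar u)+C/\ell\leq C/\ell.$$
By Lemma \ref{l:mom},
$$\omega_z\bigl(|\xi(\bar u)|\,|P|\bigr)\leq\omega_z\bigl(|\xi(\bar u)|\bigr)^{1/2}\omega_z\bigl(|\xi(\bar u)|P^2\bigr)^{1/2}\leq CM^C\ell^{-1/4}.$$
Now apply \eqref{e:wick} to $u=\one_p-\phi(p)\bar u$. Since $\|\Gamma\bar u\|_\infty\leq\|\bar u\|_2=\ell^{-1/2}$, we obtain
$$\omega_z(H\xi_p^aP)=\sum_{p'}\Gamma(p,p')\,\omega_z\Bigl(H\frac{\partial P}{\partial\xi_{p'}^a}\Bigr)+O(M^C\ell^{-1/4}).$$
This is the recursion for Gaussian moments, and the result follows by induction on the degree.
\end{proof}

We come to the main estimate. Write $\partial_\tau(\beta S^\tau)=\sum_xY_x$, where $x\in\Z_m\times\Z_n$ and $Y_x$ is the sum of $\beta\dot\nu_qs(U_q)$ over the plaquettes whose least corner lies over $x$.

\begin{prop}\label{p:key}
There is a number $\bar Y$, depending on $\beta,B,\tau$ but not on $m,n,z$, such that, whenever $\|W\|_{(2)}\leq1$,
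\begin{equation}\label{e:key}
\bigl|\omega_z\bigl(W(Y_0-\bar Y)\bigr)\bigr|\leq Cr_0^C\ell^{-1/4}(\eps^2+\iota\,\eps).
\end{equation}
Here $\iota=1$ if $W$ depends on an edge of $X_{9r_0}$, and $\iota=0$ otherwise.
\end{prop}

\begin{proof}
Call a function $F$ \emph{nearly constant} if $\omega_z(W(F-\bar F))$ satisfies the bound \eqref{e:key} for some number $\bar F$ independent of $m,n,z,W$. This property is preserved by linear combinations whose coefficients have total size at most $Cr_0^C$. For $r\leq3r_0$, remainders $O_r(\eps^3)$ are nearly constant. So is $\eps^2P$ for every $r$-polynomial $P$, by Proposition \ref{p:gauss}.

We first show that $\eps A$ is nearly constant when the $r_0$-polynomial $A$ is a triple product. Write each $\one_p$ as $\phi(p)\one_{p_0}$ plus a neutral vector. The form $X\cdot[X',X'']$ is alternating, so it suffices to treat
$$A=\xi(u)\cdot[\xi(u'),\xi(u'')]$$
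with $u$ neutral, the three vectors being supported in $X_{3r_0}$ with $\ell^1$ norm at most $2$. Apply Lemma \ref{l:ibp} to $u$, with $r=3r_0$ and $F=W\,E_a\cdot[\xi(u'),\xi(u'')]$, and sum over $a$. The leading term of \eqref{e:Dxi} contributes nothing, because $E_a\cdot[E_a,X]=0$. Using \eqref{e:slow} for the term in which $W$ is differentiated, we get
$$\omega_z(WA)=\eps\,\omega_z(WP)+O\bigl(r_0^C(\eps^2+\iota\,\eps)\bigr)$$
for a $3r_0$-polynomial $P$ that does not depend on $W$. Multiplying by $\eps\leq\ell^{-1/4}$ proves the claim.

Next we show that $\xi(u)\cdot\xi(u')$ is nearly constant when $u$ is neutral, and $u,u'$ are supported in $X_{r_0}$ with $\ell^1$ norm at most $r_0$. Apply Lemma \ref{l:ibp} with $r=r_0$ and $F=W\xi^a(u')$, and sum over $a$. This time it is the second term of \eqref{e:Dxi} that drops out, and
\begin{align*}
\omega_z\bigl(W\xi(u)\cdot\xi(u')\bigr)={}&D(\Gamma u,u')\,\omega_z(W)-\eps\,\omega_z\bigl(W\,\mathcal B\cdot\xi(u')\bigr)+\eps^2\omega_z(WP)\\
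&+\sum_{a,e}\alpha_e\,\omega_z\bigl(\xi^a(u')\,\partial_e^aW\bigr)+O(r_0^C\eps^3)
\end{align*}
for an $r_0$-polynomial $P$. The polynomial $\mathcal B\cdot\xi(u')$ is a triple product, and so has been dealt with. The sum over $a,e$ vanishes if $\iota=0$. Otherwise we apply Proposition \ref{p:gauss} with $H=\partial_e^aW$. Since $\Gau(\xi_p^a)=0$, \eqref{e:slow} shows that the sum is $O(r_0^C\ell^{-1/4}\eps)$, as required.

Finally expand $Y_0$ by \eqref{e:bch2}. Only the quadratic part remains to be considered. The total weight of the horizontal plaquettes over a square is constant in $\tau$, so $\sum_q\dot\nu_q(\phi,j_q)^2=0$ by \eqref{e:fluxj}. Therefore
$$\sum_q\dot\nu_q|\xi(j_q)|^2=\sum_q\dot\nu_q\;\xi\bigl(j_q-(\phi,j_q)\one_{p_0}\bigr)\cdot\xi\bigl(j_q+(\phi,j_q)\one_{p_0}\bigr).$$
The first vector in each product is neutral, so this sum is nearly constant.
\end{proof}

The constant $\bar Y$ changes $\log Z$ by a multiple of the area. It cancels from
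\begin{equation}\label{e:delta}
\delta(m,n)=2\log Z(m,n)-\log Z(m,2n).
\end{equation}

\begin{prop}\label{p:compare}
There is $\eta\in(0,1)$ such that the following hold for large $\beta$, if $M\leq\beta^\kappa$ and $m,n$ are even integers between $\sqrt\beta$ and $\sqrt{\beta M}\log\beta$.
\begin{itemize}
\item[(i)] $|\delta^1(m,n)-\delta^0(m,n)|\leq\beta^{-\eta}$.
\item[(ii)] $|Z_z^1/Z^1-Z_z^0/Z^0|\leq\beta^{-\eta}$ for every central $z$.
\item[(iii)] $|\E^1_{m,n}W-\E^0_{m,n}W|\leq\beta^{-\eta}\|W\|_{(2)}$ if $W$ depends on at most $\sqrt{\beta M}\log\beta$ edges.
\end{itemize}
\end{prop}

\begin{proof}
By translation invariance, and because the twist can be moved to any square,
\begin{align*}
\partial_\tau\delta^\tau(m,n)&=2mn\bigl(\E^\tau_{m,2n}(Y_0-\bar Y)-\E^\tau_{m,n}(Y_0-\bar Y)\bigr),\\
\partial_\tau(Z_z^\tau/Z^\tau)&=-mn\bigl(\omega_z(Y_0-\bar Y)-\omega_z(1)\,\E(Y_0-\bar Y)\bigr),\\
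\partial_\tau\E W&=-\sum_x\bigl(\E[W(Y_x-\bar Y)]-\E W\;\E(Y_x-\bar Y)\bigr).
\end{align*}
Here $\omega_z(1)\leq1$ by Lemma \ref{l:mom}, and $mn\eps^2\leq r_0^2$. In the last line we apply \eqref{e:key} to the translates of $W$, of which at most $Cr_0^C/\eps$ have $\iota=1$. So for $\|W\|_{(2)}\leq1$ all three derivatives are bounded by $Cr_0^C\ell^{-1/4}$. As $r_0\leq C\beta^{C\kappa}\log\beta$, this is at most $\beta^{-\theta/8}$ when $\kappa$ is small and $\beta$ is large. Integrate over $\tau$.
\end{proof}

\section{From One Torus to the Infinite Slab}\label{s:double}

In this section the action is Wilson's, and $\beta>0$ and $B$ are arbitrary. By \eqref{e:traces}, $e^{-\delta(m,n)}$ is the purity of the density operator $\Pi K^n/Z(m,n)$. The method of controlling it by doubling the two periods in turn comes from \cite{OAI}. We prove the version we need.

\begin{prop}\label{p:double}
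Suppose that $\delta_0:=\max\{\delta(L,L),\delta(2L,L)\}\leq1/100$ for some $L\geq3$.
\begin{itemize}
\item[(i)] For $m\geq L$ we have $\lambda(m)^{1/m}\geq\bigl(e^{-\delta_0}Z(L,L)\bigr)^{1/L^2}$.
\item[(ii)] The limit $\E_\infty F=\lim_{m,n\to\infty}\E_{m,n}F$ exists for every bounded $F$ depending on finitely many edges. If these edges lie over a square of side $L$, then $|\E_\infty F-\E_{2L,2L}F|\leq C\delta_0\|F\|_\infty$.
\item[(iii)] If two such functions $F,F'$ are gauge invariant, and are separated by a coordinate strip of width $r$, then their covariance under $\E_\infty$ is at most $e^{-r/L}\|F\|_\infty\|F'\|_\infty$ in modulus.
\end{itemize}
\end{prop}

\begin{proof}
Write $Z(m,n)=\lambda(m)^n(1+\Sigma(m,n))$. Then $\Sigma(m,n)$ is a sum of $n$-th powers of numbers in $[0,1]$. So it decreases in $n$, and $\Sigma(m,2n)\leq\Sigma(m,n)^2$. It follows that $\log(1+\Sigma)\leq\delta\leq2\Sigma$, and hence
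\begin{equation}\label{e:square}
\delta(m,2n)\leq3\delta(m,n)^2\qquad\text{if }\delta(m,n)\leq1/10.
\end{equation}
The symmetry of $Z$ gives the identity
$$\delta(4L,L)=2\delta(2L,L)+\delta(2L,2L)-2\delta(L,2L).$$
Therefore $\delta(4L,L)\leq3\delta_0$, and $\delta(4L,2L)\leq27\delta_0^2$ by \eqref{e:square}. Put $L_k=2^kL$, and define $\delta_k$ as $\delta_0$ with $L_k$ in place of $L$. By induction,
\begin{equation}\label{e:deltak}
\delta_{k+1}\leq27\delta_k^2,\qquad27\delta_k\leq e^{-2^k},\qquad\sum_k\delta_k\leq2\delta_0.
\end{equation}

The function $f(m,n)=(mn)^{-1}\log Z(m,n)$ is nonincreasing in both variables, and
$$f(L_k,L_k)-f(L_{k+1},L_{k+1})=\frac{\delta(L_k,L_k)}{2L_k^2}+\frac{\delta(2L_k,L_k)}{4L_k^2}.$$
Summing gives $f(L_k,L_k)-\inf f\leq\delta_k/L_k^2$. Since $m^{-1}\log\lambda(m)\geq\inf f$, this proves (i). It also gives $\log(1+\Sigma(m,L_k))\leq m\delta_k/L_k$ for $m\geq L_k$, so that
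\begin{equation}\label{e:tail}
\Sigma(m,L_k)\leq5\delta_k\qquad(L_k\leq m\leq4L_k).
\end{equation}

For (ii) we may assume, by averaging, that $F$ is gauge invariant, and that $|F|\leq1$. Suppose it is supported over a square of side $L_k$. Gauge fix the edges in direction $2$ to the identity in the strip of width $L_k$ containing this square. For $m,n\geq2L_k$ we get
$$\E_{m,n}F=\Tr\bigl(\widehat F\,\Pi K^{n-L_k}\bigr)/Z(m,n),$$
where the kernel of $\widehat F$ is bounded in modulus by that of $K^{L_k}$. Thus $\|\widehat F\|\leq\lambda(m)^{L_k}$. By \eqref{e:tail},
$$|\E_{m,n}F-\E_{m,\infty}F|\leq10\delta_k\qquad(2L_k\leq m\leq4L_k,\ n\geq2L_k),$$
and the same holds with the two directions exchanged. Changing one period at a time, we find that $|\E_{m,n}F-\E_{2L_k,2L_k}F|\leq40\delta_k$ whenever $2L_k\leq\min(m,n)\leq4L_k$. Now (ii) follows from \eqref{e:deltak}.

By \eqref{e:tail} and \eqref{e:deltak}, for $m=L_k$ the second eigenvalue of $\Pi K$ is at most $e^{-1/L}\lambda(m)$. This gives (iii) in the state $\E_{L_k,\infty}$ for strips that separate in direction $2$. Let $k\to\infty$, and use the symmetry of $\E_\infty$ for the other direction.
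\end{proof}

Under the same hypothesis, let $\gamma_{R,T}$ be the boundary of an $R\times T$ rectangle in the base layer, and put
$$w_\rho(R,T)=\E_\infty\tr\rho(U_{\gamma_{R,T}}).$$
The first part of the next result is due to Seiler \cite{Se}. The second is a form of the inequalities of \cite{BS,TY}; see also Kanazawa \cite{Ka}.

\begin{prop}\label{p:flux}
The numbers $w_\rho(R,T)$ are nonnegative, and the string tension exists:
\begin{equation}\label{e:sigma}
\sigma_\rho:=\lim_{R,T\to\infty}\frac{-\log w_\rho(R,T)}{RT}=\inf_{R,T\geq1}\frac{-\log w_\rho(R,T)}{RT}.
\end{equation}
Moreover, with $\chi=\chi_\rho$,
\begin{equation}\label{e:TY}
\sigma_\rho\geq-\frac1{L^2}\Bigl(\log\frac{\widehat Z_\chi(L,L)}{Z(L,L)}+\delta_0\Bigr).
\end{equation}
\end{prop}

\begin{proof}
Let $w(R,T)$ be the same expectation in the state $\E_{m,\infty}$. Let $c$ be a straight path of length $R$ in the slice, and let $\psi_{ij}=\rho(U_c)_{ij}\Omega$. Then
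$$w(R,T)=d_\rho^{-1}\sum_{i,j}\bigl(\psi_{ij},(K/\lambda(m))^T\psi_{ij}\bigr),$$
which is the $T$-th moment of a probability measure on $[0,1]$. So $w(R,T)^{1/T}$ is nondecreasing in $T$. This passes to the limit $w_\rho$, which is symmetric in $R,T$, and \eqref{e:sigma} follows.

Now take $m=2^kR$. For $r<m/2$, place the left side of an $r\times T$ rectangle in a mirror. The Cauchy-Schwarz inequality and \eqref{e:rp}, applied to the matrix entries of the holonomy of the other three sides, give $w(r,T)^2\leq w(2r,T)$.

For $r=m/2$ both the left and right sides lie in the mirror. Let $J,J'$ be their holonomies in the representation $\rho$, and let $A,A'$ be those of the bottom and top, all taken in the positive direction. Then
$$d_\rho\,w(m/2,T)=\sum_{i,j,i',j'}\E_{m,\infty}\bigl[A_{ij}\overline{A'_{i'j'}}\;J'_{jj'}\overline{J_{ii'}}\bigr].$$
Since $\sum|J'_{jj'}J_{ii'}|^2=d_\rho^2$, the same two inequalities give $w(m/2,T)^2\leq\E_{m,\infty}[\Phi_0\overline{\Phi_T}]$. Here $\Phi_y$ is $\Tr\rho$ of the holonomy once around the cylinder at height $y$. The vector $\Phi_0\Omega$ lies in the range of $\Pi_\chi$ and has norm at most $d_\rho$. Altogether,
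$$w(R,T)^{m/R}\leq d_\rho^2\bigl(\|\Pi_\chi K\|/\lambda(m)\bigr)^T.$$
Insert \eqref{e:sector} and Proposition \ref{p:double}(i), take the power $1/(mT)$, and let $k\to\infty$.
\end{proof}

\section{The String Tension and the Continuum Limit}\label{s:main}

We can now prove the main results. They concern Wilson's action on $\Z^2\times B$, for any $d\geq3$ and any nontrivial closed connected $G\subset U(N)$. The exponent $\kappa>0$ depends only on $G$ and $d$.

\begin{theorem}\label{t:state}
For all sufficiently large $\beta$, and all boxes $B$ with $M\leq\beta^\kappa$, the states $\E_{m,n}$ converge to a state $\E_\infty$ as $m,n\to\infty$. In this state, bounded local gauge-invariant functions $F,F'$ separated by a coordinate strip of width $r$ have covariance at most $e^{-cr/\sqrt{\beta M}}\|F\|_\infty\|F'\|_\infty$ in modulus.
\end{theorem}

\begin{proof}
Let $L$ be even, with $t=L^2/(\beta M)$ between $1$ and $\log\beta$. By Lemma \ref{l:factor}, $\delta^0(m,n)\leq2\log\zeta(\beta M,mn)$. Lemma \ref{l:heat} and Proposition \ref{p:compare}(i) then give, for Wilson's action,
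\begin{equation}\label{e:seed}
\delta_0=\max\{\delta(L,L),\delta(2L,L)\}\leq Ce^{-ct}+2\beta^{-\eta}.
\end{equation}
This is at most $1/100$ once $t$ exceeds a constant $t_0$ and $\beta$ is large. Apply Proposition \ref{p:double} with $t\in[t_0,t_0+1]$.
\end{proof}

The highest weights of the irreducible representations with a given central character are the dominant weights in one coset of the root lattice. Exactly one of them is minimal in the dominance order \cite[Ch.~VIII, \S7]{Bou}, and its Casimir number is strictly smaller than that of all the others. We write $\rho_0$ for this \emph{lowest} representation with the central character of $\rho$. Note that $\Cas(\rho_0)>0$ whenever $\rho$ is nontrivial on the center.

\begin{theorem}\label{t:tension}
For every irreducible $\rho$ there is $\eta_\rho>0$ such that, for all sufficiently large $\beta$ and all boxes with $M\leq\beta^\kappa$,
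$$\frac{\Cas(\rho_0)-\beta^{-\eta_\rho}}{2\beta M}\leq\sigma_\rho\leq\frac{\Cas(\rho)+\beta^{-\eta_\rho}}{2\beta M},$$
and $0\leq w_\rho(R,T)\leq e^{-\sigma_\rho RT}$ for all $R,T\geq1$. In particular, if $\rho=\rho_0$ then $2\beta M\sigma_\rho\to\Cas(\rho)$ as $\beta\to\infty$.
\end{theorem}

\begin{proof}
The bound on $w_\rho$ is \eqref{e:sigma}. In the rest of the proof constants may depend on $\rho$, except for the exponents of $M$ and $\ell$.

For the lower bound choose an even $L$ with
$$t=\frac{L^2}{\beta M}=\frac{\eta\log\beta}{1+\Cas(\rho_0)}+O(1).$$
By Proposition \ref{p:compare}(ii) and Lemmas \ref{l:factor} and \ref{l:heat}, with $\chi=\chi_\rho$,
$$\frac{\widehat Z_\chi(L,L)}{Z(L,L)}\leq\sum_{\chi_\pi=\chi}e^{-t\Cas(\pi)/2}+2\beta^{-\eta}\leq e^{-t\Cas(\rho_0)/2}\bigl(1+Ce^{-ct}+C\beta^{-\eta/2}\bigr).$$
Substitute this and \eqref{e:seed} into \eqref{e:TY}. As $e^{-ct}$ is bounded by a negative power of $\beta$, the lower bound follows.

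For the upper bound, by \eqref{e:sigma} it is enough to evaluate one square. Let $R=\lfloor\ell^{1/10}\rfloor$, and let $u$ be the indicator of the plaquettes of the base layer in $[0,R]^2$. The holonomy around this square is a word of length $R^2$ in the $h_p$, with exponent sums $u$. As in \eqref{e:bch2},
$$\Re\tr\rho(U_{\gamma_{R,R}})=1+\tfrac12\eps^2\tr\bigl(\rho_*(\xi(u))^2\bigr)+O_\ell(\eps^3).$$
Proposition \ref{p:gauss} holds on all large even tori. Using it with $\tau=1$, $z=I$ and $H=1$, and letting $m,n\to\infty$, we get
$$w_\rho(R,R)=1-\frac1{2\beta}\Bigl(\Cas(\rho)(u,\Gamma u)+O\bigl(M^CR^4\ell^{-1/4}\bigr)\Bigr).$$
By Lemma \ref{l:Q}, $Qu=Mu+v$, where $v$ is supported in the $O(R)$ columns along the boundary of the square and $\|v\|_2\leq CM^CR^{1/2}$. Therefore
$$M(u,\Gamma u)=R^2-(\Gamma u,v)=R^2+O(M^CR^{3/2}).$$
It follows that
$$\sigma_\rho\leq\frac{-\log w_\rho(R,R)}{R^2}=\frac{\Cas(\rho)+O(M^C\ell^{-1/20})}{2\beta M}.$$
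For $\kappa$ small, $M^C\ell^{-1/20}$ is bounded by a negative power of $\beta$.
\end{proof}

For $SU(N)$ the nontrivial lowest representations are the exterior powers $\bigwedge^k\mathbb C^N$, $1\leq k<N$, with Casimir numbers $k(N-k)(N+1)/N$. Writing $\sigma_k$ for their string tensions, we obtain \eqref{e:intro} and the Casimir scaling law
$$\lim_{\beta\to\infty}\frac{\sigma_k}{\sigma_1}=\frac{k(N-k)}{N-1}.$$
When $\rho\neq\rho_0$ the two bounds in Theorem \ref{t:tension} differ. One then expects the transverse field to screen $\rho$ down to $\rho_0$ at very large distances, provided $M>1$; we do not prove this. Our last theorem shows that no such screening is visible on the scale $\sqrt{\beta M}$.

\begin{theorem}\label{t:limit}
Let $\beta\to\infty$, and let the box $B$ vary in any way subject to $M\leq\beta^\kappa$. Let $\gamma_1,\ldots,\gamma_k$ be rectilinear loops, and draw their lattice approximations in the base layer. Then, under $\E_\infty$,
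$$\bigl(U_{\gamma_1^{(\beta M)}},\ldots,U_{\gamma_k^{(\beta M)}}\bigr)\longrightarrow(H_{\gamma_1},\ldots,H_{\gamma_k})$$
in distribution, where $H$ is the planar Yang-Mills holonomy field. In particular, for every irreducible $\rho$ and all real $R,T>0$,
$$w_\rho\bigl(\lfloor R\sqrt{\beta M}\rfloor,\lfloor T\sqrt{\beta M}\rfloor\bigr)\longrightarrow e^{-\Cas(\rho)RT/2}.$$
\end{theorem}

\begin{proof}
Let $f$ be smooth on $G^k$ with $|f|\leq1$, and let $W$ be its value on the lattice holonomies. The lattice loops have length $O(\sqrt{\beta M})$ and use each edge a bounded number of times, so $\|W\|_{(2)}$ is bounded uniformly in $\beta$. Fix a large $t$, and choose even integers $L$ with $L^2/(\beta M)\to t$.

By Proposition \ref{p:double}(ii) and \eqref{e:seed}, $\E_\infty W$ differs from $\E^1_{2L,2L}W$ by at most $Ce^{-ct}+o(1)$. By Proposition \ref{p:compare}(iii), the latter differs from $\E^0_{2L,2L}W$ by $o(1)$. By Lemmas \ref{l:factor} and \ref{l:planar}, this in turn differs from $\E f(H_{\gamma_1},\ldots,H_{\gamma_k})$ by at most $Ce^{-ct}+o(1)$. Let $\beta\to\infty$ and then $t\to\infty$.
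\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} M.~Anshelevich and A.~N.~Sengupta, \emph{Quantum free Yang-Mills on the plane}, J. Geom. Phys. \textbf{62} (2012), 330--343.

\bibitem{AP} T.~Appelquist and R.~D.~Pisarski, \emph{High-temperature Yang-Mills theories and three-dimensional quantum chromodynamics}, Phys. Rev. D \textbf{23} (1981), 2305--2317.

\bibitem{Bo} C.~Borgs, \emph{Area law for spatial Wilson loops in high-temperature lattice gauge theories}, Nuclear Phys. B \textbf{261} (1985), 455--460.

\bibitem{BS} C.~Borgs and E.~Seiler, \emph{Lattice Yang-Mills theory at nonzero temperature and the confinement problem}, Comm. Math. Phys. \textbf{91} (1983), 329--380.

\bibitem{Bou} N.~Bourbaki, \emph{Lie Groups and Lie Algebras, Chapters 7--9}, Springer, 2005.

\bibitem{BT} B.~Bringoltz and M.~Teper, \emph{Closed $k$-strings in $SU(N)$ gauge theories: $2+1$ dimensions}, arXiv:0802.1490.

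\bibitem{CNS} S.~Cao, R.~Nissim and S.~Sheffield, \emph{Expanded regimes of area law for lattice Yang-Mills theories}, preprint, 2025.

\bibitem{Ch19} S.~Chatterjee, \emph{Yang-Mills for probabilists}, arXiv:1803.01950.

\bibitem{Ch21} S.~Chatterjee, \emph{A probabilistic mechanism for quark confinement}, arXiv:2006.16229.

\bibitem{CS} I.~Chevyrev and H.~Shen, \emph{Invariant measure and universality of the 2D Yang-Mills Langevin dynamic}, arXiv:2302.12160.

\bibitem{DN} N.~V.~Dang and E.~Nohra, \emph{The Yang-Mills measure on compact surfaces as a universal scaling limit of lattice gauge models}, arXiv:2602.08591.

\bibitem{Dr} B.~K.~Driver, \emph{YM$_2$: continuum expectations, lattice convergence, and lassos}, Comm. Math. Phys. \textbf{123} (1989), 575--616.

\bibitem{Fr} J.~Fr\"ohlich, \emph{Confinement in $\Z_n$ lattice gauge theories implies confinement in $SU(n)$ lattice Higgs theories}, Phys. Lett. B \textbf{83} (1979), 195--198.

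\bibitem{FILS} J.~Fr\"ohlich, R.~Israel, E.~H.~Lieb and B.~Simon, \emph{Phase transitions and reflection positivity.~I}, Comm. Math. Phys. \textbf{62} (1978), 1--34.

\bibitem{GM} M.~G\"opfert and G.~Mack, \emph{Proof of confinement of static quarks in 3-dimensional $U(1)$ lattice gauge theory for all values of the coupling constant}, Comm. Math. Phys. \textbf{82} (1982), 545--606.

\bibitem{Gre} J.~Greensite, \emph{The confinement problem in lattice gauge theory}, arXiv:hep-lat/0301023.

\bibitem{GKS} L.~Gross, C.~King and A.~Sengupta, \emph{Two dimensional Yang-Mills theory via stochastic differential equations}, Ann. Physics \textbf{194} (1989), 65--112.

\bibitem{Gro} T.~Grover, \emph{Extensions of the Haldane gap proof: higher dimensions, near degeneracy, fermions and tensor-network states}, arXiv:2611.07400.

\bibitem{tH} G.~'t~Hooft, \emph{A property of electric and magnetic flux in non-abelian gauge theories}, Nuclear Phys. B \textbf{153} (1979), 141--160.

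\bibitem{Ka} T.~Kanazawa, \emph{Generalizing the Tomboulis-Yaffe inequality to $SU(N)$ lattice gauge theories and general classical spin systems}, arXiv:0808.3442.

\bibitem{LN} T.~Lemoine and E.~Nohra, \emph{Universality of two-dimensional Markovian holonomy fields}, arXiv:2608.15923.

\bibitem{Le} T.~L\'evy, \emph{Two-dimensional Markovian holonomy fields}, Ast\'erisque \textbf{329} (2010).

\bibitem{LW} M.~L\"uscher and P.~Weisz, \emph{On-shell improved lattice gauge theories}, Comm. Math. Phys. \textbf{97} (1985), 59--77.

\bibitem{MP} G.~Mack and V.~B.~Petkova, \emph{Comparison of lattice gauge theories with gauge groups $\Z_2$ and $SU(2)$}, Ann. Physics \textbf{123} (1979), 442--467.

\bibitem{OAI} OpenAI, \emph{The periodic spin-one Haldane gap}, preprint, 2026, \url{github.com/openai/math}.

\bibitem{OS} K.~Osterwalder and E.~Seiler, \emph{Gauge field theories on a lattice}, Ann. Physics \textbf{110} (1978), 440--471.

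\bibitem{Se} E.~Seiler, \emph{Upper bound on the color-confining potential}, Phys. Rev. D \textbf{18} (1978), 482--483.

\bibitem{Sh} H.~Shen, \emph{Anisotropic lattice Yang-Mills: mass gap at semi-strong couplings}, arXiv:2611.39042.

\bibitem{To} T.~S.~Tomar, \emph{Area law for three-dimensional $U(1)$ lattice gauge theory with the Wilson action at every coupling}, arXiv:2611.38488.

\bibitem{TY} E.~T.~Tomboulis and L.~G.~Yaffe, \emph{Finite temperature $SU(2)$ lattice gauge theory}, Comm. Math. Phys. \textbf{100} (1985), 313--341.

\end{thebibliography}

\end{document}
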